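# The Asymptotically Exact Separation of Randomized and Quantum Query Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor of $1+o(1)$, how many classical queries may be needed to replace $t$ quantum queries, for every $t=\Omega(\log N)$. Among partial Boolean functions on $N$ bits with bounded-error quantum query complexity at most $t$, the largest randomized query complexity is
$$(1+o(1))\,N^{1-\frac1{2t}}.$$
For example, $\frac12\log_2N$ quantum queries are worth half of the input, and $\omega(\log N)$ are worth almost all of it. In the latter case we also find the number of bits that a classical algorithm can always skip: it is $(1+o(1))\frac{N\ln N}{2t}$ as long as $t\le N^{o(1)}$. The separations of Sherstov, Storozhenko, and Wu and of Bansal and Sinha have the same exponent, but they lose logarithmic factors and have quantum advantage $2^{-\Theta(t)}$. Our quantum algorithm has arbitrarily small constant error.

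## 1. Introduction

How much can quantum queries save over classical ones? For a partial Boolean function $f$, let $Q_\epsilon(f)$ and $R_\epsilon(f)$ denote its quantum and randomized query complexities with error $\epsilon$. The question is to determine
$$\mathcal R(N,t)=\max\{R_{1/3}(f): f\text{ is a partial function on }\{-1,1\}^N,\ Q_{1/3}(f)\le t\}.$$

### 1.1. Forrelation and rorrelation

Aaronson and Ambainis [2] proposed $k$-fold *forrelation* as the extremal problem. It asks for an entry of a product in which $k$ diagonal matrices, holding the input, alternate with Hadamard transforms. Tal [13] replaced the Hadamard transform with a random orthogonal matrix and called the result *rorrelation*. Sherstov, Storozhenko, and Wu [10] proved that rorrelation on $N=kn$ bits has randomized query complexity
$$\Omega\left(\frac{n^{1-1/k}}{k(\log n)^{2-1/k}}\right),\qquad k\le\tfrac13\log n-1.$$
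Independently, Bansal and Sinha [5] obtained $\Omega(k^{-29}(n/\log kn)^{1-1/k})$ for forrelation. In both cases, $\lceil k/2\rceil$ quantum queries give advantage $2^{-\Theta(k)}$. An optimal bounded-error separation for a growing number of queries is posed as an open problem in [10].

In the other direction, Bravyi, Gosset, Grier, and Schaeffer [6] showed that $\mathcal R(N,t)=O(tN^{1-1/2t})$. This bound is trivial for $t=\Omega(\log N)$.

### 1.2. Our results: the separation

We study a variant of rorrelation in which each input bit controls a block of about $\log N$ diagonal entries.

**Theorem 1.1.** *Fix $\epsilon,\eta\in(0,1/2)$, and let $t=t(N)$ satisfy $\Omega(\log N)\le t\le N^{o(1)}$. With probability $1-o(1)$ over its defining matrices, the block rorrelation problem $f$ on $N$ bits satisfies*
$$Q_\epsilon(f)\le t,\qquad R_{\frac12-\epsilon}(f)\ge N^{1-\frac{1+\eta}{2t}}.$$

The lower bound has no hidden factor, not even a constant one. In particular, it is stronger than the $O(\log N)$ versus $\tilde\Omega(N)$ gap conjectured in [2].

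### 1.3. Our results: the simulation

Theorem 1.1 is best possible.

**Theorem 1.2.** *For every $\epsilon\in(0,1/2)$ there is a constant $C$ with the following property. If $f$ is a partial Boolean function on $\Sigma^N$, for any finite alphabet $\Sigma$, and $Q_{\frac12-\epsilon}(f)\le t$ for an integer $t\ge1$, then*
$$R_\epsilon(f)\le (Ct)^{\frac1{2t}}\,N^{1-\frac1{2t}}.$$

**Corollary 1.3.** *If $t=\Omega(\log N)$, then $\mathcal R(N,t)=(1+o(1))N^{1-1/2t}$. If $\omega(\log N)\le t\le N^{o(1)}$, then*
$$N-\mathcal R(N,t)=(1+o(1))\frac{N\ln N}{2t}.$$

*Proof.* Combine Theorem 1.2 with Theorem 1.1 for arbitrarily small $\eta$. For the first claim, apply Theorem 1.1 with $\min\{t,\lceil\log^2N\rceil\}$ queries. ∎

Thus, for fixed $p\in(0,1)$, the least quantum query complexity of a function that requires $pN$ classical queries is $(1+o(1))\frac{\ln N}{2\ln(1/p)}$.

### 1.4. Limitations of previous analyses

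The hard distributions in [5, 10, 13] use independent Gaussian vectors for the different links of the matrix product. Each link loses a constant factor of amplitude, which accounts for the advantage $2^{-\Theta(k)}$. Moreover, the Fourier weight bounds used there carry a logarithmic factor per level, so the resulting lower bounds are $o(N)$ for every $k$. We use neither ingredient.

### 1.5. Our approach

Let $s(x)$ be the amplitude that the quantum algorithm estimates. Our hard distributions are the uniform distribution reweighted by $(1\pm s(x))^L$, for a large $L$. We show that on a typical leaf of a decision tree, both weights have nearly their global average. There are three steps.

1. We expand the weights in spherical harmonics. Averaging over the unread bits of a layer contracts every nonconstant harmonic, and it does so reliably enough for a union bound over all sets of unread bits. Used alone, this step would lose a factor of 2 in $t$. Aaronson's subcube argument for forrelation [1] has a similar loss.
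2. We separate $s$ from its mean $\bar s$ on the subcube. If no unread bit carries an unusually large amplitude, then the harmonics are essentially determined by $\bar s$. A few extra queries remove the heavy bits, in the spirit of [3].
3. The second harmonic now equals $\bar s^2$ up to a negligible error. Its average over the leaves does not depend on the tree and is tiny. Hence $\bar s$ is tiny on most leaves, however adaptively they were chosen.

The simulation reads a random set of coordinates and then runs an estimator that minimizes a strongly convex objective. Strong convexity makes the estimator stable under reading one more coordinate. As a result, one sample serves all $2t$ query gates, whereas [6] samples afresh for each gate. Our recurrence resembles the variance recurrence of [6] and the progress bounds of the multiplicative adversary method [11].

### 1.6. Related work and future directions

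It was recently shown that $\mathcal R(N,1)=\Theta(\sqrt{N/\log N})$ [14], so Corollary 1.3 does not extend to all $t$. We do not determine the lower-order factors for $t=o(\log N)$, or the order of $N-\mathcal R(N,t)$ for $t=N^{\Omega(1)}$. As in [10], our function is not explicit.

## 2. Preliminaries

### 2.1. General notation

We write $u\cdot v=\sum u_iv_i$, without conjugation, and $\mathbf e$ for the first standard basis vector. A quantum query to $x\in\Sigma^N$ is a unitary $\sum_i|i\rangle\langle i|\otimes V(x_i)$, which includes the usual phase and bit-flip oracles.

We use concentration of measure on $SO(n)$ and on the unit sphere [9]. If $F$ is $\lambda$-Lipschitz in the geodesic metric (Hilbert–Schmidt on $SO(n)$), then for an absolute constant $c_0>0$,
$$\Pr[F\ge\mathbb EF+u]\le\exp(-c_0nu^2/\lambda^2).\tag{2.1}$$

### 2.2. Harmonic polynomials

The following facts are standard [4, 7, 12]. For entire functions on $\mathbb C^n$, put $\|f\|^2=\mathbb E|f(\gamma)|^2$, where $\gamma$ is a standard complex Gaussian vector. Monomials are orthogonal, and multiplication by $z_i$ is adjoint to $\partial_i$. Between degrees $\ell-1$ and $\ell$, both $u\cdot z$ and $u\cdot\nabla$ have operator norm $\|u\|\sqrt\ell$. An orthogonal matrix acts unitarily by $\pi(U)f(z)=f(U^\top z)$. When homogeneous polynomials of degree $\ell$ are viewed as symmetric tensors, $\pi(U)=U^{\otimes\ell}$.

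Let $\mathcal H_\ell$ be the space of homogeneous polynomials of degree $\ell$ annihilated by the Laplacian $\Delta$. It is irreducible under $SO(n)$ for $n\ge3$, and its dimension $h_\ell$ satisfies
$$\max\left\{\binom n\ell,\binom{n+\ell-2}\ell\right\}\le h_\ell\le\binom{n+\ell-1}\ell.$$
The polynomials are the orthogonal sum of the spaces $(z\cdot z)^i\mathcal H_\ell$, and $\Delta$ multiplies squared norms on such a space by $2i(2i+2\ell+n-2)$. So if $f^{[i]}$ is the component of $f$ in $\bigoplus_\ell(z\cdot z)^i\mathcal H_\ell$, then
$$\|\Delta^if\|^2\ge(2n)^i\|f^{[i]}\|^2.\tag{2.2}$$

Let $P_\ell$ be the Gegenbauer polynomials for the unit sphere of $\mathbb R^n$, normalized by $P_\ell(1)=1$. Under the law of a coordinate of a random unit vector, they are orthogonal with squared norms $1/h_\ell$. There is a real unit vector $z_\ell\in\mathcal H_\ell$, proportional to the harmonic projection of $(\mathbf e\cdot z)^\ell$, such that for every orthogonal $W$,
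$$P_\ell(\mathbf e\cdot W\mathbf e)=\langle z_\ell,\pi(W^\top)z_\ell\rangle=\mathbb E_\xi(\mathbf e\cdot W\mathbf g)^\ell,\qquad\mathbf g=\mathbf e+\mathrm i\xi.\tag{2.3}$$
Here $\xi$ is a uniformly random unit vector orthogonal to $\mathbf e$. Note that $\mathbf g\cdot\mathbf g=0$.

### 2.3. The block rorrelation problem

Let $\epsilon,\eta,t$ be as in Theorem 1.1. Put
$$k=2t,\qquad b=\lfloor N/k\rfloor,\qquad n=bm,\qquad p=N^{-(1+\eta)/k},\qquad\zeta=\eta/40.$$
Here $m\le k$ is a multiple of 6 with $m=(c_1+o(1))\ln N$. Since $p=\Omega(1)$, we may fix a constant $0<\theta\le\zeta p/4$. Let $L=C_0n$, where the integer $C_0=C_0(\epsilon)$ is chosen in Section 5.2. The small constant $c_1>0$ is chosen last, in Lemma 4.1. Observe that $k=n^{o(1)}$ and $b=n^{1-o(1)}$. Throughout, $N$ is sufficiently large.

The input consists of $k$ *layers* of $b$ bits each, and the remaining bits are ignored. Split the coordinates of $\mathbb R^n$ into $b$ blocks of size $m$, and write $v^{(i)}$ for block $i$ of a vector $v$. Let $D_j$ multiply block $i$ by $x_{j,i}$. For independent uniformly random $U_1,\dots,U_{k+1}\in SO(n)$, define
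$$W_x=U_{k+1}D_kU_k\cdots D_1U_1,\qquad s(x)=\mathbf e\cdot W_x\mathbf e.$$
Set $f(x)=1$ if $s(x)\ge1-2\epsilon$, and $f(x)=0$ if $s(x)\le-1+2\epsilon$. Elsewhere $f$ is undefined.

## 3. Random reflections

Let $R$ negate a uniformly random subspace of $\mathbb R^n$ of a given dimension and fix its orthogonal complement. Put $a=\operatorname{tr}R/n$. We bound the even moments of $\langle f,\pi(R)f\rangle$ for a fixed real unit vector $f\in\mathcal H_\ell$. In Lemma 3.1, $n$ may be any large integer.

It is easier to study
$$M=\langle f,\pi(U^\top DU)f\rangle,$$
where $U\in SO(n)$ is uniform and $D$ is diagonal with independent $\pm1$ entries of mean $a$. The most likely value of $\operatorname{tr}D$ is $an$, and conditioned on this value, $U^\top DU$ is distributed as $R$. Passing from $M$ to $R$ therefore costs at most a factor of $n+1$ in every even moment.

The squared entries of the tensor $U^{\otimes\ell}f$, normalized, form a distribution $\nu_U$ on words $w\in[n]^\ell$, and $M=\mathbb E_{w\sim\nu_U}\prod_jD_{w_jw_j}$. By Schur's lemma, the rank-one projection onto $\pi(U)f$ averages to $1/h_\ell$ times the projection onto $\mathcal H_\ell$. Hence
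$$\text{on average over }U,\text{ each multiset of letters has probability at most }1/h_\ell.\tag{3.1}$$

### 3.1. Low degree

**Lemma 3.1.** *For every $\vartheta\in(0,1)$, all sufficiently small $\kappa>0$ have the following property. If $\ell\ge1$, $q\ge2$ is even, and $q\ell\le4\kappa n$, then*
$$\mathbb E\langle f,\pi(R)f\rangle^q\le2(n+1)\max\{|a|,\vartheta\}^{(1-\vartheta)q\ell}.$$

*Proof.* Choose $K$ with $e^4K^{-\vartheta/2}\le\vartheta/2$, and assume $8K\kappa\le1$. For $T\subseteq[n]$ with $|T|\le4\kappa n$, define
$$\operatorname{rep}_T(w)=\ell-|\{w_1,\dots,w_\ell\}\setminus T|,\qquad Y_T(U)=\mathbb E_{w\sim\nu_U}K^{\operatorname{rep}_T(w)}.$$
Use (3.1) and evaluate the generating function of multisets at $y=\ell/n$. This gives
$$\mathbb EY_T\le\frac{y^{-\ell}}{h_\ell}\left(1+\frac y{1-Ky}\right)^n(1-Ky)^{-|T|}\le e^{3\ell}.$$

Next, let $\Xi$ be the diagonal matrix with entries $K^{\operatorname{rep}_T(w)}$, and let $v=U^{\otimes\ell}f$, so that $Y_T=\langle v,\Xi v\rangle$. The derivative of $Y_T$ along a skew-symmetric matrix $A$ of Hilbert–Schmidt norm 1 is $2\sum_j\langle v,\Xi A_jv\rangle$, where $A_j$ applies $A$ to the $j$th tensor factor. Changing one letter changes $\operatorname{rep}_T$ by at most 1, so $\|\Xi^{1/2}A_j\Xi^{-1/2}\|\le\sqrt K$. Thus $\ln Y_T$ is $2\ell\sqrt K$-Lipschitz, and (2.1) gives
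$$\Pr[Y_T>e^{4\ell}]\le e^{-c_0n/4K}.$$
For small $\kappa$, a union bound shows that $Y_T\le e^{4\ell}$ for all such $T$, except with probability $\frac12\vartheta^{4\kappa n}\le\frac12\vartheta^{q\ell}$.

Fix $U$ with this property, and concatenate $q$ independent words from $\nu_U$. Let $J$ be $q\ell$ minus the number of distinct letters. Exposing the words one at a time, with $T$ the set of letters seen so far, gives $\mathbb EK^J\le e^{4q\ell}$. Hence $\Pr[J\ge\vartheta q\ell/2]\le\frac12\vartheta^{q\ell}$.

Finally, $\mathbb E_DM^q=\mathbb E\,a^{O}$, where $O\ge q\ell-2J$ counts the letters that occur an odd number of times. Altogether, $\mathbb EM^q\le|a|^{(1-\vartheta)q\ell}+\vartheta^{q\ell}$. ∎

### 3.2. High degree

Here we use the fact that $SO(3)$ has no nontrivial representation of dimension less than 3, as in the theory of quasirandom groups [8].

**Lemma 3.2.** *If $3\mid n$ and $\kappa n\le\ell\le C_0n$, then for some $c=c(\kappa,C_0)>0$,*
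$$\mathbb E\langle f,\pi(R)f\rangle^2\le2(n+1)e^{-c(1-|a|)n}.$$

*Proof.* Group the coordinates into triples. Without changing the law of $M$, we may conjugate $D$ by an independent uniform element of $SO(3)$ on each triple. Fix $v=\pi(U)f$, and view $M^2$ as a matrix coefficient at $v\otimes v$.

On a given triple, $D$ is plus or minus a half-turn with probability $\frac34(1-a^2)$, and is $\pm I$ otherwise. The average of a uniformly random half-turn acts on the irreducible representation of dimension $2j+1$ as $(-1)^j/(2j+1)$. So the averaged operators of the triples are symmetric and commute, and each has absolute value at most $(1-\alpha)I+\alpha\,\mathrm{Inv}$. Here $\alpha=(1-a^2)/2$, and $\mathrm{Inv}$ projects onto the invariants of that copy of $SO(3)$. Expanding the product,
$$\mathbb E[M^2\mid U]\le\mathbb E_J\,\mathbb E_{g\in SO(3)^J}\langle v,\pi(g)v\rangle^2,$$
where $J$ contains each triple independently with probability $\alpha$.

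By Schur orthogonality, the inner expectation is at most $\sum_\lambda\|v_\lambda\|^2/\dim\lambda$, summed over the isotypic components of $v$. Polynomials of odd degree in a triple contain no $SO(3)$-invariants. Thus, if $O(w)$ counts the triples that contain an odd number of the letters of $w$, with multiplicity, then
$$\mathbb EM^2\le\mathbb E(1-2\alpha/3)^{O(w)}.$$

Compare the letter multiplicities with independent geometric variables of ratio $y=\ell/(n+\ell)$. These give each multiset of size $\ell$ probability $y^\ell(1-y)^n\ge n^{-O(1)}/h_\ell$, and they make the triples odd independently with probability $\Omega(1)$. By (3.1) and Hoeffding's inequality, $O(w)=\Omega(n)$ except with probability $e^{-\Omega(n)}$. The claim follows. ∎

### 3.3. A single layer

Let $n'\in\{n-1,n\}$ and $\theta\le\rho\le1$. Take $(1-\rho)b$ mutually orthogonal $m$-dimensional subspaces of $\mathbb R^{n'}$, in uniformly random position. Let $R$ negate each of them independently with a common probability in $[\frac12-\frac1k,\frac12]$. Let $G$ be the average of $\pi(R)$ over the negations alone. Thus $G$ is a random operator with $0\preceq G\preceq I$.

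**Lemma 3.3.** *There are constants $\kappa,c_2>0$, independent of $c_1$, such that the following hold for every real unit harmonic polynomial $f$ of degree $\ell$ on $\mathbb R^{n'}$.*

*(i) If $1\le\ell\le\kappa b$, then $\mathbb E\langle f,Gf\rangle^{\kappa n/\ell}\le e^{O(n/k)}\rho^{(1-\theta)\kappa n}$.*

*(ii) If $\kappa b<\ell\le L$ and $n'=n$, then $\mathbb E\langle f,Gf\rangle^m\le2(n+1)e^{-c_2(1-\rho)n}$.*

*Proof.* Take $\vartheta=\theta/2$ in Lemma 3.1. For $\ell\le\kappa n$, put $q=2\lceil\kappa n/2\ell\rceil$, so that $\kappa n\le q\ell\le3\kappa n$. If $w$ subspaces are negated, then $a=1-2mw/n'$.

(i) We have $\max\{|a|,\vartheta\}\le\rho\,e^{|a-\rho|/\theta}$ and $\mathbb E|a-\rho|=O(1/k)$. By the bounded differences inequality,
$$\mathbb Ee^{\ell|a-\rho|/\theta}\le\exp\left(O(\ell/k)+O\left(\frac{\ell^2(1-\rho)}{\theta^2b}\right)\right)\le e^{O(\ell/k)}\rho^{-\theta\ell/2}$$
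when $\kappa$ is small. Minkowski's inequality and Lemma 3.1 now bound the $L^q$ norm of $\langle f,Gf\rangle$ by $(2n+2)^{1/q}e^{O(\ell/k)}\rho^{(1-\theta)\ell}$. This proves (i), because $\kappa n/\ell\le q$.

(ii) If $\ell\le\kappa n$, then $q\le m$ and Lemma 3.1 applies. Otherwise Lemma 3.2 applies. Since $|\langle f,\pi(R)f\rangle|\le1$, in both cases each fixed pattern of negations satisfies
$$\mathbb E\langle f,\pi(R)f\rangle^m\le2(n+1)e^{-c(1-|a|)n}$$
for a constant $c>0$. Also, $(1-|a|)b=2\min\{w,b-w\}\ge2\theta w$. By Minkowski's inequality, the $L^m$ norm of $\langle f,Gf\rangle$ is at most
$$(2n+2)^{1/m}\,\mathbb Ee^{-2c\theta w}\le(2n+2)^{1/m}e^{-c_2(1-\rho)b}.\qquad∎$$

## 4. Block rorrelation on subcubes

### 4.1. Admissible subcubes

Consider a subcube $\mathcal C\subseteq\{-1,1\}^{kb}$, and let $E_j$ be its set of free bits in layer $j$. Put
$$p_j=1-|E_j|/b,\qquad r_j=\sqrt{p_1\cdots p_j},\qquad r=r_k.$$
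Call $\mathcal C$ *admissible* if $p_j\ge\theta$ for all $j$ and $1\le r^2n^{1+30\zeta}\le4$. In that case $r_{j-1}=\Theta(r_j)$, and the number of free bits lies between $\theta b\ln n$ and $2b\ln n$. Each input therefore lies in at most $(ek)^{2b\ln n}=n^{o(n)}$ admissible subcubes. We say that an event is *overwhelming* if it fails with probability $n^{-\Omega(n)}$ over the matrices $U_j$.

Fix an admissible $\mathcal C$. Let $\mathbb E_{\mathcal C}$ denote the average over $x\in\mathcal C$, and let $\bar D_j=\mathbb E_{\mathcal C}D_j$. Define
$$V_j=U_j\bar D_{j-1}U_{j-1}\cdots\bar D_1U_1,\qquad\varphi_k=U_{k+1}^\top\mathbf e,\qquad\varphi_{j-1}=U_j^\top\bar D_j\varphi_j,$$
and put $A_\ell=\|\mathbb E_{\mathcal C}\,\pi(W_x^\top)z_\ell\|$.

**Lemma 4.1.** *With overwhelming probability:*

*(i) $\|V_{j+1}\|\le n^\zeta r_j$ and $n^{-\zeta}\le\|\varphi_j\|\,r_j/r\le n^\zeta$ for $0\le j\le k$;*

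*(ii) $A_\ell\le(n^\zeta r)^\ell$ for $1\le\ell\le\kappa b$;*

*(iii) $\sum_{\kappa b<\ell\le L}h_\ell A_\ell\le e^{-n}$.*

*Proof.* (i) As a fixed vector passes through the layers in either direction, its squared length is multiplied by independent Beta variables $B_j$, with
$$\mathbb EB_j^u=\prod_{i=p_jn/2}^{n/2-1}\frac i{i+u}\le p_j^{\,u-\theta|u|}\qquad\text{for }u=\pm\theta^2n/10.$$
Since $r^2\ge n^{-2}$ and $\theta\le\zeta/4$, Markov's inequality shows that with overwhelming probability, $\prod B_j/p_j\in[n^{-\zeta},n^\zeta]$ for every interval of layers. This bounds $\|\varphi_j\|$. For $\|V_{j+1}\|$, take a union bound over a $\frac12$-net of the sphere with $5^n$ points.

(ii) Apply the factors of $\mathbb E_{\mathcal C}\pi(W_x^\top)$ one at a time. The operator $\mathbb E_{\mathcal C}\pi(D_j)$ is an orthogonal projection followed by an isometry, and it is preceded by a fresh random rotation. So it multiplies the squared norm by $\langle f,Gf\rangle$, where $f$ is the current normalized vector and $G$ is as in Lemma 3.3, with $\rho=p_j$ and negation probability $\frac12$. Hence
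$$\mathbb EA_\ell^{2\kappa n/\ell}\le e^{O(n)}r^{2(1-\theta)\kappa n},$$
and Markov's inequality gives the claim.

(iii) In the same way, Lemma 3.3(ii) gives $\mathbb EA_\ell^{2m}\le(2n+2)^kn^{-c_2\theta n}$. So with overwhelming probability, $A_\ell\le n^{-c_2\theta n/4m}$ for all these $\ell$. Since $\sum_{\ell\le L}h_\ell\le2^{n+L}$, the claim holds when $c_1$ is small enough. ∎

### 4.2. Analytic preliminaries

The next lemma describes the effect of one free bit. Its point is that the loss is of *fourth* order in the perturbation. Let $\Pi$ be the projection onto even functions on $\mathbb C^m$.

**Lemma 4.2.** *Let $0<\sigma\le1/8$ and $u,w\in\mathbb C^m$. Suppose that $\alpha=(\|u\|+\|w\|)/\sqrt\sigma$ is at most a sufficiently small absolute constant times $\sigma$. Define*
$$Af(z)=\tfrac12\left(e^{u\cdot z'}f(z')+e^{-u\cdot z'}f(-z')\right),\qquad z'=e^{-2\sigma}(z+w).$$
*Then $A^*A\preceq(1+O(\alpha^4/\sigma))\,(\Pi+2\sigma(I-\Pi))$, with an absolute implied constant.*

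*Proof.* Let $\Gamma f(z)=f(e^{-\sigma}z)$ and $K_uf=\Gamma(e^{u\cdot z}f)$. Translation by $w$ is adjoint to multiplication by $e^{\bar w\cdot z}$, so $A=K_{\bar w}^*\Pi K_u$. The operator $f\mapsto\Gamma((u\cdot z)^jf)$ has norm at most
$$\|u\|^j\sup_\ell e^{-\sigma\ell}\ell^{j/2}\le\alpha^j\sqrt{j!}.$$
Summing the exponential series gives $\|K_u-\Gamma\|\le2\alpha$, and likewise for $K_{\bar w}$. Hence $\|A-\Gamma^2\Pi\|=O(\alpha)$.

Now $\Pi K_u1=\cosh(e^{-\sigma}u\cdot z)$ and $K_{\bar w}^*1=1$, and symmetrically with $u,\bar w$ exchanged. So $A1$, $A^*1$, and $A^*A1$ are all within $O(\alpha^2)$ of the constant function 1. Moreover, $\langle1,A1\rangle=\cosh(e^{-2\sigma}u\cdot w)=1+O(\alpha^4)$, whence $\|A1\|^2=1+O(\alpha^4)$. For a constant $c$ and $f\perp1$, it follows that
$$\begin{aligned}\|A(c+f)\|^2&\le(1+O(\alpha^4))|c|^2+O(\alpha^2)|c|\,\|f\|+e^{-4\sigma}\|\Pi f\|^2+O(\alpha)\|f\|^2\\&\le(1+O(\alpha^4/\sigma))|c|^2+e^{-4\sigma}\|\Pi f\|^2+2\sigma\|f\|^2.\end{aligned}$$
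It remains to note that $e^{-4\sigma}+2\sigma\le1$. ∎

### 4.3. Central moments

Put $\ell_0=\lfloor n^{1/2-12\zeta}\rfloor$, and fix $\mathbf g=\mathbf e+\mathrm i\xi$. Define
$$X_j=D_jU_j\cdots D_1U_1\mathbf g,\qquad\psi_j=\mathbb E_{\mathcal C}X_j,\qquad\Psi_j(z)=\mathbb E_{\mathcal C}\,e^{z\cdot(X_j-\psi_j)}.$$
Let $v_j$ be the Taylor polynomial of $\Psi_j$ of degree $\ell_0$. The layers are independent on $\mathcal C$, so $\Psi_j=\mathcal B_j\Psi_{j-1}$, where
$$\mathcal B_jv(z)=\mathbb E_{\mathcal C}\left[e^{z\cdot(D_j-\bar D_j)V_j\mathbf g}\;v(U_j^\top D_jz)\right].$$
This operator never lowers degrees. Thus $v_0=1$, and $v_j$ is the truncation of $\mathcal B_jv_{j-1}$ to degree $\ell_0$.

Let $G_j$ be the average of $\pi(U_j^\top DU_j)$, where $D$ negates each block of $E_j$ independently with probability $\frac12-\frac1k$. These reflections fix $\varphi_{j-1}$, because $U_j\varphi_{j-1}=\bar D_j\varphi_j$ vanishes on the free blocks. So $G_j$ acts only on the variables in $\varphi_{j-1}^\perp$. Expand
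$$v_{j-1}(w\varphi_{j-1}+z)=\sum_{a,i,\ell}w^a(z\cdot z)^iH_{a,i,\ell}(z),\qquad w\in\mathbb C,\quad z\in\varphi_{j-1}^\perp,\tag{4.1}$$
with $H_{a,i,\ell}$ harmonic and homogeneous of degree $\ell$. Let $\omega_j\in[\sqrt{p_j},1]$ be the least number such that all these polynomials satisfy
$$\langle H_{a,i,\ell},G_jH_{a,i,\ell}\rangle\le\omega_j^{2\ell}\|H_{a,i,\ell}\|^2.$$

**Lemma 4.3.** *With overwhelming probability, $\prod_j\omega_j\le n^\zeta r$ for all but an $e^{-n}$ fraction of the vectors $\xi$.*

*Proof.* Fix $\xi$ and condition on $\varphi_0,\dots,\varphi_k$, which are almost surely nonzero. The matrices $U_1,\dots,U_k$ remain independent, each uniform subject to $U_j\varphi_{j-1}=\bar D_j\varphi_j$. Condition further on $U_1,\dots,U_{j-1}$. Then the polynomials in (4.1) are fixed, and $G_j$ is distributed as in Lemma 3.3 with $n'=n-1$.

Apply part (i) of that lemma to the $n^{O(1)}$ real and imaginary parts of these polynomials. This bounds the conditional expectation of $\omega_j^{2\kappa n}$ by $e^{O(n/k)}p_j^{(1-\theta)\kappa n}$. As in Lemma 4.1(ii), the desired inequality is then overwhelming for each fixed $\xi$. Fubini's theorem and Markov's inequality complete the proof. ∎

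Call an admissible subcube *regular* if the conclusions of Lemmas 4.1 and 4.3 hold. Call it *flat* if for every $j$ and every $i\in E_j$,
$$\|(V_j\mathbf e)^{(i)}\|\le n^{2\zeta-1/2}r_j,\qquad\|\varphi_j^{(i)}\|\le n^{2\zeta-1/2}r/r_j.\tag{4.2}$$
Put $\Lambda=n^{1/2-7\zeta}/r=\Theta(n^{1+8\zeta})$.

**Theorem 4.4.** *Let $\mathcal C$ be regular and flat. Then for all but an $e^{-\sqrt n}$ fraction of the vectors $\xi$,*
$$\frac1{\ell!}\left|\mathbb E_{\mathcal C}(\mathbf e\cdot W_x\mathbf g-\varphi_0\cdot\mathbf g)^\ell\right|\le2\Lambda^{-\ell},\qquad\ell=1,\dots,\ell_0.$$

*Proof.* The function $\xi\mapsto\|V_j\xi\|_4$ is $\|V_j\|$-Lipschitz and has mean $O(n^{-1/4}\|V_j\|)$. By (2.1), it is $O(n^{-1/4}\|V_j\|)$ except with probability $e^{-2\sqrt n}$. Fix $\xi$ for which this holds for all $j$ and $\prod\omega_j\le n^\zeta r$. Since $\sum_i\|v^{(i)}\|^4\le m\|v\|_4^4$ for every $v$, flatness gives
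$$\sum_{i\in E_j}\|(V_j\mathbf g)^{(i)}\|^4=O(n^{8\zeta-1}r_j^4),\qquad\sum_{i\in E_j}\|\varphi_j^{(i)}\|^4\le n^{8\zeta-1}(r/r_j)^4.\tag{4.3}$$

Define
$$\Lambda_j=(2-j/k)\Lambda,\qquad\tau_0=n^{1/4-3\zeta},\qquad\tau_j=e^{-2/k}\tau_{j-1}/\omega_j.$$
By the choice of $\xi$ and Lemma 4.1(i),
$$e^{-2}n^{1/4-4\zeta}\le\tau_jr_j\le n^{1/4-3\zeta},\qquad\frac{\tau_j\sqrt{\ell_0}}{\|\varphi_j\|}=O(\Lambda n^{-\zeta}).\tag{4.4}$$
Introduce the norms
$$\|v\|_j^2=\mathbb E|v(\lambda\varphi_j+\tau_j\gamma)|^2,$$
where $\lambda$ is uniform on the circle $|\lambda|=\Lambda_j$ and $\gamma$ is a standard complex Gaussian vector in $\varphi_j^\perp$. Homogeneous parts of different degrees are orthogonal in this norm. We will show that
$$\|v_j\|_j^2\le(1+n^{-\zeta})\|v_{j-1}\|_{j-1}^2.\tag{4.5}$$
This suffices. Indeed, it implies $\mathbb E_\lambda|v_k(\lambda\varphi_k)|^2\le\|v_k\|_k^2\le2$, and the quantities in the theorem are the absolute values of the coefficients of $\lambda\mapsto v_k(\lambda\varphi_k)$.

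*Step 1: removing the perturbation.* Let $\tau=\tau_{j-1}/\omega_j$ and $f_\lambda(z)=v_{j-1}(\lambda\varphi_{j-1}+\tau z)$. The quantity $\|v_j\|_j$ can only increase if we replace $v_j$ by $\mathcal B_jv_{j-1}$ and let $\gamma$ be Gaussian in all of $\mathbb C^n$.

The function $z\mapsto(\mathcal B_jv_{j-1})(\lambda\varphi_j+\tau_jz)$ is obtained from $\pi(U_j)f_\lambda$ by a tensor product of operators, one per block. On a fixed block, the operator is the substitution $z\mapsto\pm e^{-2/k}z$, a contraction. On a free block $i$, it is the operator of Lemma 4.2 with
$$\sigma=1/k,\qquad u=\tau(V_j\mathbf g)^{(i)},\qquad w=\lambda\varphi_j^{(i)}/\tau_j.$$
By (4.3) and (4.4), the corresponding parameters satisfy $\sum_i\alpha_i^4=O(k^2n^{-4\zeta})$. Since $k=n^{o(1)}$, Lemma 4.2 applies to every free block and gives
$$\|v_j\|_j^2\le(1+n^{-3\zeta})\,\mathbb E_\lambda\langle f_\lambda,G_jf_\lambda\rangle.\tag{4.6}$$

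*Step 2: contraction.* By (4.1), $\|v_{j-1}\|_{j-1}^2=\sum_iN_i$, where
$$N_i=\sum_{a,\ell}\Lambda_{j-1}^{2a}\,\tau_{j-1}^{2\ell+4i}\,\|(z\cdot z)^iH_{a,i,\ell}\|^2.$$
On the right side of (4.6), the variable $w$ of (4.1) takes the value $\lambda+\tau\gamma_0/\|\varphi_{j-1}\|$, for a standard complex Gaussian scalar $\gamma_0$. This value is invariant in law under rotations of $\mathbb C$, so its distinct powers are orthogonal. For $1\le a\le\ell_0$, its $L^{2a}$ norm is at most $\Lambda_j+\tau\sqrt{\ell_0}/\|\varphi_{j-1}\|\le\Lambda_{j-1}$, by (4.4). Therefore
$$\mathbb E_\lambda\langle f_\lambda,G_jf_\lambda\rangle\le\sum_{a,i,\ell}\Lambda_{j-1}^{2a}\,\tau^{2\ell+4i}\,\omega_j^{2\ell}\,\|(z\cdot z)^iH_{a,i,\ell}\|^2\le\sum_i\theta^{-2i}N_i.\tag{4.7}$$

*Step 3: the nonharmonic terms.* Write $\psi=\psi_{j-1}$. Since $X_{j-1}\cdot X_{j-1}=\mathbf g\cdot\mathbf g=0$, the function $e^{\psi\cdot z}\Psi_{j-1}(z)$ is harmonic. Let $\partial$ be the unit derivative along $\varphi_{j-1}$, and let $\Delta_\perp=\Delta-\partial^2$. Then
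$$\Delta_\perp\Psi_{j-1}=\mathcal D\Psi_{j-1},\qquad\mathcal D=-\partial^2-2\psi\cdot\nabla-\psi\cdot\psi.$$
These operators commute, and $\mathcal D$ lowers degrees by at most 2. So $\Delta_\perp^iv_{j-1}$ is the truncation of $\mathcal D^iv_{j-1}$ to degree $\ell_0-2i$.

Consider polynomials of degree at most $\ell_0$ with the norm $\|\cdot\|_{j-1}$. A unit derivative orthogonal to $\varphi_{j-1}$ has operator norm at most $\sqrt{\ell_0}/\tau_{j-1}$. The derivative $\partial$ has norm at most $\ell_0/(\Lambda\|\varphi_{j-1}\|)$, which is smaller by (4.4). Also, $\tau_{j-1}\|\psi\|=O(n^{1/4-2\zeta})$. Hence $\tau_{j-1}^2\|\mathcal D\|=O(n^{1/2-4\zeta})$. Applying (2.2) in dimension $n-1$,
$$N_i\le n^{-i}\tau_{j-1}^{4i}\|\Delta_\perp^iv_{j-1}\|_{j-1}^2\le O(n^{-8\zeta})^i\,\|v_{j-1}\|_{j-1}^2.$$
Together with (4.6) and (4.7), this proves (4.5). ∎

### 4.4. Main result on subcubes

Define
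$$\bar s=\mathbb E_{\mathcal C}\,s(x)=\varphi_0\cdot\mathbf e,\qquad\operatorname{err}(\mathcal C)=\sum_{\ell=1}^Lh_\ell\,|\mathbb E_{\mathcal C}P_\ell(s(x))|.$$

**Theorem 4.5.** *Uniformly over regular flat subcubes,*
$$\mathbb E_{\mathcal C}P_2(s(x))=\bar s^2+o(n^{-2}),\qquad\operatorname{err}(\mathcal C)\le(1+o(1))e^{2n|\bar s|}-1.$$

*Proof.* Put $\mu=\varphi_0\cdot\mathbf g=\bar s+\mathrm i\,\varphi_0\cdot\xi$. Since $\|\varphi_0\|=O(n^{-1/2-14\zeta})$, we have
$$\mathbb E_\xi\mu^2=\bar s^2+o(n^{-2}),\qquad\mathbb E_\xi e^{2n|\mu|}\le(1+o(1))e^{2n|\bar s|}.$$
The first claim now follows from (2.3) and the case $\ell=2$ of Theorem 4.4.

For the second claim, note that $|\mathbb E_{\mathcal C}P_\ell(s)|\le A_\ell$, and that $h_\ell\le(2n)^\ell/\ell!$ for $\ell\le n$. If $\ell_0<\ell\le\kappa b$, then
$$h_\ell A_\ell\le(2en^{1+\zeta}r/\ell_0)^\ell=O(n^{-2\zeta})^\ell.$$
With Lemma 4.1(iii), this shows that the degrees above $\ell_0$ contribute $o(1)$.

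By (2.3), the remaining degrees contribute at most the average over $\xi$ of
$$\sum_{\ell=1}^{\ell_0}\frac{(2n)^\ell}{\ell!}\left|\mathbb E_{\mathcal C}(\mathbf e\cdot W_x\mathbf g)^\ell\right|.\tag{4.8}$$
If $\xi$ satisfies Theorem 4.4, then expanding each power around $\mu$ bounds (4.8) by
$$e^{2n|\mu|}\Big(1+2\sum_{\ell\ge1}(2n/\Lambda)^\ell\Big)-1.$$
For every $\xi$, the polynomial $(\mathbf g\cdot z)^\ell$ is harmonic, and so $|\mathbb E_{\mathcal C}(\mathbf e\cdot W_x\mathbf g)^\ell|\le\|\mathbf g\|^\ell A_\ell$. Thus (4.8) never exceeds $\exp(4n^{1+\zeta}r)=e^{o(\sqrt n)}$, and the exceptional $\xi$ contribute $o(1)$. ∎

## 5. Quantum versus classical query complexity

### 5.1. Refining a decision tree

**Lemma 5.1.** *With probability $1-o(1)$ over the matrices, every decision tree of depth at most $pN$ can be extended so that the leaf $\mathcal C$ of a uniformly random input has $\operatorname{err}(\mathcal C)=o(1)$ with probability $1-o(1)$. The bounds are uniform over trees.*

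*Proof.* By Lemmas 4.1 and 4.3 and a union bound, we may assume that all but an $e^{-n}$ fraction of the inputs lie in no irregular admissible subcube.

*Reaching an admissible subcube.* At a leaf, the average of the $p_j$ is at most $pN/kb=p+o(1-p)$. Query further bits in each layer until $p_j\ge\theta$. The average is now at most $p+3\theta(1-p)\le p^{1-\zeta}$. By the AM–GM inequality,
$$r^2\le p^{(1-\zeta)k}\le n^{-1-30\zeta}.$$
Query arbitrary further bits until $r^2\ge n^{-1-30\zeta}$. Each query multiplies $r^2$ by at most $1+1/\theta b$. So the subcube is now admissible, and it stays admissible for the next $o(b)$ queries, during which every $r_j$ changes by a factor of $1+o(1)$.

*Reaching a flat subcube.* As long as some free bit violates (4.2), query it. Consider
$$\Phi=\sum_{j=0}^k\left(\frac{\|V_{j+1}\mathbf e\|^2}{r_j^2}+\frac{\|\varphi_j\|^2r_j^2}{r^2}\right),$$
with the weights $r_j$ frozen at the start of this stage. The vectors in this sum are martingales under the queries. Querying bit $i$ of layer $j$ moves $V_{j+1}\mathbf e$ by $\|(V_j\mathbf e)^{(i)}\|$ and moves $\varphi_{j-1}$ by $\|\varphi_j^{(i)}\|$. So each query raises $\Phi$ by $\Omega(n^{4\zeta-1})$ in expectation. On the other hand, $\Phi=O(kn^{2\zeta})$ on regular subcubes, and $\Phi\le n^{O(1)}$ always.

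Divide the stage into phases of $T=\lceil n^{1-3\zeta/2}\rceil$ queries, and let $q_i$ be the probability of completing $i$ phases. Comparing the two bounds during phase $i+1$ gives
$$q_{i+1}T\cdot\Omega(n^{4\zeta-1})\le q_i\cdot O(kn^{2\zeta})+n^{O(1)}e^{-n},$$
so $q_{i+1}\le n^{-\zeta/3}q_i+e^{-n/2}$. Stop after $\lceil30/\zeta\rceil$ phases, which is $o(b)$ queries. The final leaf is regular and flat except with probability $O(n^{-10})$.

*Bounding the mean.* By (2.3), $\mathbb E_xP_2(s(x))=\langle z_2,\pi(U_1^\top)y\rangle$ for a vector $y$ independent of $U_1$. Partition the cube into fixed admissible subcubes. Then $\|y\|$ is at most the average of their values $A_2$, and Lemma 4.1(ii) gives $\mathbb E\|y\|^2=o(n^{-2})$. By Schur's lemma, the mean square of $\mathbb E_xP_2(s(x))$ over the matrices is $\mathbb E\|y\|^2/h_2=o(n^{-4})$. So we may also assume that
$$\mathbb E_xP_2(s(x))=o(n^{-2}),$$
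an event that does not depend on the tree.

Now average the first identity of Theorem 4.5 over the leaves, using $|P_2|\le1$ on the exceptional ones. We obtain $\mathbb E\,\bar s^2=o(n^{-2})$. Hence $n|\bar s|=o(1)$ with probability $1-o(1)$, and the second part of Theorem 4.5 finishes the proof. ∎

### 5.2. The quantum-classical separation

*Proof of Theorem 1.1.* The quantum algorithm is that of [2]. With $t$ queries, prepare
$$\tfrac1{\sqrt2}\left(|0\rangle\otimes D_tU_t\cdots D_1U_1\mathbf e\;+\;|1\rangle\otimes U_{t+1}^\top D_{t+1}\cdots U_k^\top D_kU_{k+1}^\top\mathbf e\right).$$
Measuring the first qubit in the Hadamard basis gives acceptance probability $(1+s(x))/2$. Thus $Q_\epsilon(f)\le t$.

For the lower bound, let $u$ be a coordinate of a random unit vector in $\mathbb R^n$, and define
$$F_\pm(y)=\frac{(1\pm y)^L}{\mathbb E(1+u)^L}.$$
Since $\Pr[u\ge1-\epsilon]\ge e^{-O(n)}$, a large enough $C_0=C_0(\epsilon)$ ensures that
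$$\mathbb E[F_+(u)\,\mathbf 1_{u<1-2\epsilon}]\le e^{O(n)}\left(\frac{2-2\epsilon}{2-\epsilon}\right)^L=o(1).$$
For fixed $x$, the value $s(x)$ is distributed as $u$. So with probability $1-o(1)$, the density $F_+(s(x))$ has mass $o(1)$ outside $f^{-1}(1)$. Likewise, $F_-(s(x))$ has mass $o(1)$ outside $f^{-1}(0)$.

We have $F_\pm=1+\sum_{\ell=1}^La_\ell^\pm h_\ell P_\ell$, where $|a_\ell^\pm|=|\mathbb EF_\pm(u)P_\ell(u)|\le1$. Hence $|\mathbb E_{\mathcal C}F_\pm(s)-1|\le\operatorname{err}(\mathcal C)$ for every subcube. Because $F_\pm\ge0$, Lemma 5.1 yields
$$\mathbb E_x[g(x)F_\pm(s(x))]\ge\mathbb E_xg(x)-o(1)\tag{5.1}$$
for every $\{0,1\}$-valued decision tree $g$ of depth at most $pN$. By linearity, the same holds when $g$ is the acceptance probability of a randomized algorithm of that cost.

Taking $g=1$ shows that $\mathbb E_xF_\pm(s)\ge1-o(1)$ with probability $1-o(1)$. These nonnegative quantities have mean 1 over the matrices, so they are in fact $1+o(1)$ with probability $1-o(1)$.

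Suppose now that a randomized algorithm of cost at most $pN$, with acceptance probability $g$, computes $f$ with error $\frac12-\epsilon$. Applying (5.1) to $1-g$ and to $g$ gives
$$1-o(1)\le\mathbb E_x[(1-g)F_+(s)]+\mathbb E_x[gF_-(s)]\le2\left(\tfrac12-\epsilon\right)+o(1),$$
a contradiction. Therefore $R_{1/2-\epsilon}(f)>pN=N^{1-(1+\eta)/2t}$. ∎

### 5.3. The classical simulation

This section is independent of the previous ones and has its own notation. Let a quantum algorithm make $t$ queries and accept with probability $(1+T(x))/2$. With $k=2t$, we can write
$$T(x)=\langle v,\psi_k(x)\rangle,\qquad\psi_j(x)=A_jO_j(x)\psi_{j-1}(x).$$
Here $v$ and $\psi_0$ are fixed unit vectors, each $A_j$ is a fixed contraction, and each $O_j$ is a query or its inverse.

**Lemma 5.2.** *Let $\mu$ be a distribution on $\Sigma^N$, let $p\in(0,1)$, and let $\lambda>0$. There is an algorithm that reads each coordinate independently with probability $p$, makes at most $2/\lambda$ further queries in expectation over $x\sim\mu$, and outputs a real number $Y$ with*
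$$\mathbb E(T(x)-Y)^2\le10\sqrt{\lambda p^{1-k}}.$$

*Proof.* Let $S$ be the sampled set, and put $\delta=1-p$. Write $\mathbb E_S$ for expectation conditioned on $S$ and $x|_S$. An *estimator* is a distribution on decision trees with real leaves. Denote its output by $Y$ and its mean output on $x$ by $G(x)$. After seeing $x|_S$, run an estimator that minimizes
$$J=\mathbb E_S(T-Y)^2+\mathbb E_S(T-G)^2+\lambda\,\mathbb E_S[\text{number of further queries}].$$

A minimizer exists. Trees of the same shape can be merged by averaging their labels, and there are finitely many shapes. Parametrize each shape by its probability $w$ and its labels times $\sqrt w$, ignoring leaves of probability zero. Then $J$ extends continuously and has compact sublevel sets. At a minimum, shapes with $w=0$ have zero parameters.

Let $G_S$ be the mean output of the minimizer, and put $g_S=T-G_S$. Comparison with the estimator $Y=0$ gives $J\le2$, which bounds the number of queries. Optimality under shifting all labels gives $\mathbb E_Sg_S=0$. Optimality under scaling all labels gives $\mathbb E_S[(T-Y)Y+g_SG_S]=0$, and hence
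$$\mathbb E_S(T-Y)^2+\mathbb E_Sg_S^2=2\,\mathbb E_S[g_ST].\tag{5.2}$$

*Stability.* Mixing the minimizer with a small multiple of another estimator, with objective $J'$ and mean output $G'$, shows that $J'-J\ge\mathbb E_S(G'-G_S)^2$. For $i\notin S$, consider the estimator that queries $i$ and then runs the minimizer for $S\cup\{i\}$. It has $J'\le J+\lambda$, because the old estimator remains available after the query. Therefore
$$\mathbb E_S(g_{S\cup\{i\}}-g_S)^2\le\lambda.\tag{5.3}$$

*The recurrence.* Put $a_j^2=\mathbb E\|\mathbb E_S[g_S\psi_j]\|^2$, so that $a_0=0$. Let $\psi_{j,i}$ be the component of $\psi_j$ with query index $i$. The next query applies a unitary $V(x_i)$ to it, so
$$a_{j+1}^2\le\mathbb E\sum_i\|\mathbb E_S[g_SV(x_i)\psi_{j,i}]\|^2.$$
For $i\in S$, the unitary is known, and these terms contribute at most $a_j^2$.

For $i\notin S$, write $g_S=g_{S\cup\{i\}}+(g_S-g_{S\cup\{i\}})$. Jensen's inequality and the identity $\Pr[S]=\frac\delta p\Pr[S\cup\{i\}]$ give
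$$\mathbb E\sum_{i\notin S}\|\mathbb E_S[g_{S\cup\{i\}}V(x_i)\psi_{j,i}]\|^2\le\mathbb E\sum_{i\notin S}\|\mathbb E_{S\cup\{i\}}[g_{S\cup\{i\}}\psi_{j,i}]\|^2\le\frac\delta p\,a_j^2.$$
By the Cauchy–Schwarz inequality and (5.3), the corresponding sum for $g_S-g_{S\cup\{i\}}$ is at most $\lambda\,\mathbb E\sum_{i\notin S}\|\psi_{j,i}\|^2\le\lambda\delta$. Thus
$$a_{j+1}^2\le a_j^2+\delta\left(a_j/\sqrt p+\sqrt\lambda\right)^2.$$
In terms of $y_j=p^{(j-1)/2}a_j/\sqrt\lambda$, this reads
$$y_{j+1}^2\le y_j^2+2\delta p^{j/2}y_j+\delta p^j.$$
Summing over $j$ shows that $y=\max_jy_j$ satisfies $y^2\le4y+1$, so $y<5$. Finally, (5.2) gives $\mathbb E(T-Y)^2\le2a_k\le10\sqrt{\lambda p^{1-k}}$. ∎

*Proof of Theorem 1.2.* The claim is trivial for $k\ge N$, so assume $k<N$. By Yao's minimax principle, it suffices to achieve error $\epsilon$ under an arbitrary distribution $\mu$ on the domain of $f$. On that domain, $|T|\ge2\epsilon$ and the sign of $T$ determines $f$.

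Apply Lemma 5.2 with $p=(k/N)^{1/k}$ and $\lambda=\epsilon^6p^{k-1}/100$. The sign of $Y$ is wrong with probability at most $\epsilon/4$. By the inequalities of Chebyshev and Markov, the total number of queries is at most
$$pN+O_\epsilon\left(\sqrt{p(1-p)N}+p^{1-k}\right)$$
except with probability $\epsilon/2$, in which case we abort.

Our choice of $p$ gives $p^{1-k}=pN/k$. Moreover, $k(1-p)\le p^{1-k}$, so $p(1-p)N\le(pN/k)^2$. The cost is therefore at most
$$\left(1+\frac{O_\epsilon(1)}k\right)pN\le(Ct)^{\frac1{2t}}N^{1-\frac1{2t}}.\qquad∎$$
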